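\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{definition}{Definition}

\def\E{\mathbb{E}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\A{\mathbb{A}}
\def\B{\mathcal{B}}
\def\d{\delta}
\def\e{\epsilon}
\def\a{\alpha}
\def\b{\beta}
\def\ol{\overline}
\def\wh{\widehat}

\title{Algebraic patterns and higher-degree uniformity for functions on finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gowers and Wolf conjectured that the average associated with a system of linear forms is controlled by the $U^{s+1}$ norm precisely when the $(s+1)$st powers of the forms are linearly independent. This is now a theorem, and Manners has proved it with polynomial bounds. We show that neither the criterion nor the polynomial bound requires the pattern to be linear. Over finite fields of large characteristic, both hold for every geometrically irreducible variety over $\Q$ that is invariant under translations and dilations and has no two coordinates identically equal. In particular, they hold for every pattern $x+P_1(y),\dots,x+P_k(y)$ in which the $P_i$ are distinct forms of a common degree in any number of variables. These statements follow from a result that determines the true complexity of any non-degenerate algebraic family of linear systems. No inverse theorem for the higher uniformity norms is used.
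\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

To count the copies of a pattern inside a dense set, one usually begins by asking which uniformity norm controls the count. If the pattern is a set $V$ of $k$-tuples of elements of a finite Abelian group, this means finding the least $s$ such that
\[
\Lambda_V(f_1,\dots,f_k)=\E_{u\in V}f_1(u_1)\cdots f_k(u_k)
\]
is small whenever the $f_i$ are bounded and one of them has small $U^{s+1}$ norm. This $s$ is called the \emph{true complexity} of the pattern. Here and below, $\E$ denotes an average, and a function is \emph{bounded} if its values are complex numbers of modulus at most 1.

Suppose that $V$ is parametrized by pairwise independent linear forms $L_1,\dots,L_k$. Gowers and Wolf \cite{GW1} conjectured that its true complexity is the least $s$ for which $L_1^{s+1},\dots,L_k^{s+1}$ are linearly independent. They proved this in $\F_p^n$ for large $p$ \cite{GW2}, and in \cite{GW3} they proved the first non-trivial case in $\Z_N$, with a doubly exponential bound. The qualitative conjecture in $\Z_N$ was proved by Green and Tao \cite{GT2} for systems satisfying a flag condition, and by Altman \cite{Al} in general. The question of good bounds was settled by Manners \cite{M1,M2}, who showed by an intricate sequence of applications of the Cauchy--Schwarz inequality that the dependence is always polynomial.

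Much less is known when $V$ is not linear. Peluse \cite{Pe} obtained a power-saving count for progressions $x,x+P_1(y),\dots,x+P_k(y)$ with $P_i(0)=0$ and the $P_i$ linearly independent. These have complexity zero. Kuca \cite{K1,K2} proposed an analogue of the Gowers--Wolf conjecture for polynomial progressions, and proved it qualitatively for several classes by means of equidistribution on nilmanifolds. See also the transference results of Altman and Sawhney \cite{AS} and the survey \cite{K3}. To our knowledge, polynomial control by the optimal norm has been available only for special families of non-linear patterns.

In this paper we treat the algebraic patterns that have the same two symmetries as arithmetic progressions. A variety $V\subset\A^k$ is \emph{translation-dilation invariant} if $(x+tu_1,\dots,x+tu_k)\in V$ whenever $u\in V$ and $x,t$ are scalars. We write $\F$ for a finite field and $q$ for its order, and $\Lambda_V$ now denotes the average over $V(\F)$.

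\begin{theorem}\label{varieties}
Let $k\geq 2$ and $s\geq 0$. Let $V\subset\A^k$ be a geometrically irreducible, translation-dilation invariant variety defined over $\Q$, not contained in any hyperplane $u_i=u_j$. Suppose that $u_1^{s+1},\dots,u_k^{s+1}$ are linearly independent as functions on $V$. Then there are constants $c,C>0$ such that, for every finite field $\F$ of sufficiently large characteristic and all bounded functions $f_1,\dots,f_k$ on $\F$,
\[
|\Lambda_V(f_1,\dots,f_k)|\leq C\Bigl(\min_i\|f_i\|_{U^{s+1}}+q^{-1}\Bigr)^c.
\]
If these powers are linearly dependent, then for every such $\F$ there are bounded functions with $\Lambda_V(f_1,\dots,f_k)=1$ and $\min_i\|f_i\|_{U^{s+1}}\leq Cq^{-c}$.
\end{theorem}

There is no assumption on the degree, dimension or singularities of $V$, and $V$ need not have a parametrization. For polynomial patterns we obtain the following statement.

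\begin{corollary}\label{forms}
Let $k\geq2$, and let $P_1,\dots,P_k\in\Z[y_1,\dots,y_m]$ be distinct forms of the same positive degree, where one of them is allowed to be zero. Then both conclusions of Theorem \ref{varieties} hold for the average
\[
\E_{x\in\F}\E_{y\in\F^m}\prod_{i=1}^kf_i(x+P_i(y)),
\]
with the polynomials $(x+P_i(y))^{s+1}$ in place of the functions $u_i^{s+1}$.
\end{corollary}

For example, as $P$ runs over the binary quadratic forms, the polynomials $(x+P)^S$ span a space of dimension $1+3+\dots+(2S+1)=(S+1)^2$. A pattern made from $k$ generic binary quadratic forms therefore has true complexity exactly $\lceil\sqrt k\rceil-2$. When $k=10$ this is 2, although the linear system obtained by treating $y_1^2$, $y_1y_2$ and $y_2^2$ as independent variables has true complexity 1.

In the square-independent case, which is the subject of \cite{GW3}, the average can be evaluated.

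\begin{corollary}\label{squares}
Let $V$ be as in Theorem \ref{varieties}, with $u_1^2,\dots,u_k^2$ linearly independent on $V$, and let $W$ be the linear span of $V$. Then $\Lambda_V(f_1,\dots,f_k)=\Lambda_W(f_1,\dots,f_k)+O(q^{-c})$ for all bounded functions $f_i$, provided that the characteristic is sufficiently large.
\end{corollary}

A translation-dilation invariant variety is swept out by the linear systems $x+tw_1,\dots,x+tw_k$, one for each $w\in V$. Our main result concerns more general families of linear systems, which need not be translation invariant.

\begin{definition}
Let $Z\subset\A^m$ be a geometrically irreducible closed subvariety defined over $\Q$, and let $k\geq2$. A \emph{family of linear systems} over $Z$ consists of forms
\[
L_i^w(x)=\sum_{u=1}^ra_{iu}(w)x_u\qquad(1\leq i\leq k),
\]
where the $a_{iu}$ are integer polynomials. It is \emph{non-degenerate} if $L_1^w,\dots,L_k^w$ are pairwise linearly independent for some $w\in Z(\C)$. It is \emph{$S$th-power independent} if the $k$ functions $(w,x)\mapsto L_i^w(x)^S$ are linearly independent on $Z(\C)\times\C^r$.
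\end{definition}

Given a finite-dimensional vector space $G\neq\{0\}$ over $\F$ and functions $f_i$ on $G$, put
\[
\Lambda_w(f_1,\dots,f_k)=\E_{x\in G^r}\prod_{i=1}^kf_i(L_i^w(x)),\qquad \Lambda^*=\E_{w\in Z(\F)}|\Lambda_w|.
\]
A non-degenerate family is $S$th-power independent for every $S\geq k-1$, so the number $s$ in the next statement is well defined.

\begin{theorem}\label{main}
Fix a non-degenerate family of linear systems over $Z$. Let $s$ be the largest positive integer for which it is not $s$th-power independent, or $0$ if there is none. There is a constant $c>0$ such that, if the characteristic of $\F$ is sufficiently large, then
\[
\Lambda^*(f_1,\dots,f_k)\leq 2\Bigl(\min_i\|f_i\|_{U^{s+1}}+q^{-1}\Bigr)^c
\]
for every $G$ and all bounded functions $f_i$ on $G$. If $Z$ is a point then the term $q^{-1}$ can be omitted.

If $s\geq1$, then there are bounded functions with $\Lambda_w(f_1,\dots,f_k)=1$ for every $w$ and $\min_i\|f_i\|_{U^s}\leq(s/q)^{1/2^s}$.
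\end{theorem}

The case where $Z$ is a point is due to Manners, and we obtain a different proof of it. One cannot deduce the general case by applying his theorem to each $\Lambda_w$. For instance, the system $x+tw_1,\dots,x+tw_k$ has true complexity $k-2$ for every fixed $w$ with distinct coordinates, so all the gain in Theorem \ref{varieties} comes from comparing different values of $w$. Moreover, the coefficients $a_{iu}(w)$ are unbounded, and Manners \cite{M1} showed that no bound for individual systems can be uniform in the coefficients.

Let us outline the proof. We lower the order of the controlling norm one step at a time. At each step we may assume that the functions are dual functions, and we then find that the large Fourier frequencies of their derivatives satisfy a linear relation for each of many $w$. If the frequencies depended exactly multilinearly on the directions of differentiation, we could hope to combine these relations and show that the frequencies vanish. There are two difficulties. The first is that we have relations only for $w$ in an unknown dense set, and that the multilinearity is only over $\Z$ and not over $\F$. In \S\ref{cubes} we show that every dense set contains boundedly many points whose relations imply what we want, by an identity with bounded integer coefficients. The second difficulty is that the multilinearity is only approximate. In \S\ref{computing} we arrange the calculation so that each error lies in a small set that does not depend on one of the directions. Such errors turn out to be harmless, and there is no need to describe them.

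Several ingredients are borrowed. Degree lowering by way of dual functions originates with Peluse \cite{Pe}, and the replacement argument in \S\ref{final} is what Manners \cite{M2} calls stashing. Lemma \ref{pieces} is essentially from Gowers's proof of Szemer\'edi's theorem \cite{Go}. Estimates like Lemma \ref{lowarity} are used by Peluse and Prendiville \cite{PP}. The positivity in Lemma \ref{blowup} is of the kind that Lovett \cite{Lo} used to prove the subadditivity of analytic rank.

We should also say what we do not prove. The linear rulings are essential to the argument, so we do not settle the problem for inhomogeneous progressions. We find the best norm that controls all $k$ functions, and not the best norm for each function separately. Finally, we make no attempt to estimate $c$.

\section{Dual functions and their basic properties}\label{dual}

For a function $f$ on a finite Abelian group, let $\Delta_hf(u)=f(u)\ol{f(u+h)}$. If $h=(h_1,\dots,h_e)$, then $\Delta_h$ means $\Delta_{h_1}\cdots\Delta_{h_e}$. The uniformity norms are given by $\|f\|_{U^e}^{2^e}=\E_{u,h}\Delta_hf(u)$. They increase with $e$, and $\|f\|_{U^1}=|\E f|$. The \emph{dual function} of order $e$ of a function $g$ is
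\[
D_eg(u)=\E_{h_1,\dots,h_e}\prod_{\omega\in\{0,1\}^e\setminus\{0\}}\mathcal C^{|\omega|}g(u+\omega\cdot h),
\]
where $\mathcal C$ is complex conjugation. Thus $\E_ug(u)D_eg(u)=\|g\|_{U^e}^{2^e}$, the function $D_1g$ is constant, and $D_e$ commutes with tensor products.

Fix a non-trivial additive character $\chi$ of $\F$ and a dot product on $G$, and write $\wh g(\xi)=\E_ug(u)\chi(-\xi\cdot u)$. We shall need the identities
\begin{equation}\label{identities}
D_2g(u)=\sum_\xi|\wh g(\xi)|^2\,\ol{\wh g(\xi)}\,\chi(-\xi\cdot u),\qquad
|\wh g(\xi)|^2=\E_{u,t}\Delta_tg(u)\chi(\xi\cdot t).
\end{equation}

From now on the family is fixed, and all constants may depend on it. We fix integer polynomials that generate the ideal of $Z$, and always assume that the characteristic of $\F$ is large in terms of these data. Let $d=\dim Z$. The reduction of $Z$ is then geometrically irreducible of dimension $d$. By the Lang--Weil estimates \cite{LW}, $|Z(\F)|=(1+O(q^{-1/2}))q^d$, and a polynomial of bounded degree that does not vanish identically on the reduction has $O(q^{d-1})$ zeros in $Z(\F)$.

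For each pair of forms, choose a $2\times2$ minor of their coefficients that does not vanish identically on $Z$, and let $\mu$ be the product of these minors. Replacing $Z$ by $\{(w,y):w\in Z,\ y\mu(w)=1\}$ does not affect $s$. It changes $\Lambda^*$ by $O(1/q)$, and not at all if $Z$ is a point, so it costs us at most a decrease in $c$. In proving the upper bound in Theorem \ref{main} we therefore assume that $L_1^w,\dots,L_k^w$ are pairwise independent for \emph{every} $w\in Z(\F)$.

Our starting point is the following standard consequence of the Cauchy--Schwarz inequality (see \cite{GT1,GW1}).

\begin{lemma}\label{gvn}
Let $k\geq 2$, let $L_1,\dots,L_k$ be pairwise independent linear forms over $\F$, and let $f_1,\dots,f_k$ be bounded functions on $G$. Then $|\E_x\prod_if_i(L_i(x))|\leq\min_i\|f_i\|_{U^{k-1}}$.
\end{lemma}

The next lemma allows us to differentiate a dual function in a way that lowers its order.

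\begin{lemma}\label{derivative}
Let $\rho:H\to\Gamma$ be a homomorphism of finite Abelian groups, let $f$ and $g$ be bounded functions on $H$ and $\Gamma$ respectively, and let $e\geq2$. Then
\[
|\E_{v\in H}f(v)D_eg(\rho v)|^2\leq\E_{z\in H}|\E_{v\in H}\Delta_zf(v)\,D_{e-1}(\Delta_{\rho z}g)(\rho v)|.
\]
\end{lemma}

\begin{proof}
In the definition of $D_eg(u)$, the factors with $\omega_e=1$ depend on $u$ only through $u+h_e$. Averaging over $h_e$ therefore gives
\[
D_eg(u)=\E_{h\in\Gamma^{e-1}}b(h)\prod_{\omega\in\{0,1\}^{e-1}\setminus\{0\}}\mathcal C^{|\omega|}g(u+\omega\cdot h)
\]
for a bounded function $b$. Substitute this into the left-hand side and remove $b$ by applying the Cauchy--Schwarz inequality in $h$. On writing the two copies of $v$ as $v$ and $v+z$, we obtain the result.
\end{proof}

Let $U_w\subset\F^k$ and $V_w\subset G^k$ be the images of $\F^r$ and $G^r$ under $(L_1^w,\dots,L_k^w)$. If $v\in U_w$ and $x\in G$, then $vx=(v_1x,\dots,v_kx)$ lies in $V_w$. The annihilator of $V_w$ is
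\[
V_w^\perp=\Bigl\{\xi\in G^k:\sum_iv_i\xi_i=0\text{ for every }v\in U_w\Bigr\}.
\]
Given $z=(z_1,\dots,z_n)\in V_w^n$, we write $z^{(i)}=(z_{1,i},\dots,z_{n,i})$. For each fixed $w$ and $i$, if $z$ is uniform on $V_w^n$ then $z^{(i)}$ is uniform on $G^n$.

\begin{corollary}\label{dualcor}
Let $S\geq1$, let $n=S-1$, and let $g_1,\dots,g_k$ be bounded functions on $G$.

(i) If $f_j$ is bounded and $f_i=D_Sg_i$ for every $i\neq j$, then $|\Lambda_w(f_1,\dots,f_k)|\leq\|f_j\|_{U^S}$.

(ii) We have
\[
|\Lambda_w(D_{S+1}g_1,\dots,D_{S+1}g_k)|^{2^n}\leq\E_{z\in V_w^n}\sum_{\xi\in V_w^\perp}\prod_{i=1}^k\bigl|\wh{\Delta_{z^{(i)}}g_i}(\xi_i)\bigr|^3.
\]
\end{corollary}

\begin{proof}
In both cases we apply Lemma \ref{derivative} $n$ times with $H=V_w$, using the Cauchy--Schwarz inequality between applications. For (i), take $f(v)=f_j(v_j)$ and $g=\bigotimes_{i\neq j}g_i$. Since a dual function of order 1 is a constant, we find that
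\[
|\Lambda_w|^{2^n}\leq\E_{h\in G^n}|\E_u\Delta_hf_j(u)|\leq\|f_j\|_{U^S}^{2^n}.
\]
For (ii), take $f=1$ and $g=\bigotimes_ig_i$, and expand the resulting dual functions of order 2 using \eqref{identities}.
\end{proof}

\section{Cubes on varieties and a tensor identity}\label{cubes}

This section contains our only use of the independence hypothesis. We would like to find parameters $w_\a$ and vectors $v_0^\a,\dots,v_n^\a\in U_{w_\a}$ such that the tensor
\[
\sum_\a v^\a_{0,i}\otimes\dots\otimes v^\a_{n,i}\in\F\otimes_\Z\dots\otimes_\Z\F
\]
vanishes when $i\neq j$ and is a non-zero multiple of $1\otimes\dots\otimes1$ when $i=j$. Furthermore, this should follow from a fixed identity among integers, and it should be possible to find the $w_\a$ in any dense set. Here is the precise statement.

\begin{proposition}\label{identity}
Let $S\geq1$ and $n=S-1$, suppose that the family is $S$th-power independent, and let $1\leq j\leq k$. There are positive integers $M,R,N,C$, and integers $c^\a_{a,i,l}$ indexed by $\a\in[M]$, $0\leq a\leq n$, $i\in[k]$ and $l\in[R]$, such that
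\begin{equation}\label{tensor}
\sum_{\a=1}^M\prod_{a=0}^nc^\a_{a,i,l_a}=
\begin{cases}N&\text{if $i=j$ and $l_0=\dots=l_n=1$,}\\0&\text{otherwise,}\end{cases}
\end{equation}
and such that the following holds. Call $(w_1,\dots,w_M)\in Z(\F)^M$ \emph{admissible} if there are $\b_1,\dots,\b_R\in\F$ with $\b_1=1$ such that, for all $\a$ and $a$, the vector $v_a^\a$ with coordinates
\begin{equation}\label{vectors}
v^\a_{a,i}=\sum_{l=1}^Rc^\a_{a,i,l}\b_l
\end{equation}
belongs to $U_{w_\a}$. Then there is a probability measure on the admissible tuples that gives measure at least $\eta^C$ to $W^M$ whenever $0<\eta\leq1/2$, the set $W\subset Z(\F)$ has density at least $\eta$, and either $q\geq\eta^{-C}$ or $Z$ is a point.
\end{proposition}

The $w_\a$ will be the vertices of cubes, taken in several different systems of coordinates on $Z$. We need two lemmas, in both of which $K$ is an algebraically closed field of characteristic zero. The first is a familiar Noetherian argument.

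\begin{lemma}\label{line}
Let $y,h_1,h_2,\ldots\in K^D$. Let $Y\subset K^D$ be a Zariski closed set that contains $y+\sum_{t\in\omega}h_t$ for every finite set $\omega$ of positive integers. Then $Y$ contains the line $y+Kh_t$ for some $t$.
\end{lemma}

\begin{proof}
Let $H_t$ be the closure of the set of non-empty finite subsums of $h_t,h_{t+1},\dots$. These closed sets decrease, so $H_t=H_{t+1}$ for some $t$. Then $h_t+H_t=h_t+H_{t+1}\subset H_t$. Since $h_t\in H_t$, every positive integer multiple of $h_t$ lies in $H_t$, and hence so does $Kh_t$. Finally, $y+H_t\subset Y$.
\end{proof}

Suppose that $d\geq1$, and let $\Pi$ be the affine space of $d$-tuples $\pi=(\pi_1,\dots,\pi_d)$ of polynomials of degree at most $S$ on $\A^m$. The points at infinity of $Z$ form a projective variety of dimension $d-1$. Hence, for $\pi$ in a non-empty open subset of $\Pi$, the degree-$S$ parts of $\pi_1,\dots,\pi_d$ have no common zero there. For such $\pi$, the morphism $\pi:Z\to\A^d$ is finite and surjective. Let $\mathcal P$ be the set of integer points of this open subset. It is Zariski dense in $\Pi(K)$.

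\begin{lemma}\label{diagonal}
Let $Y\subset Z(K)^S$ be Zariski closed. Suppose that for every $\pi\in\mathcal P$ there is a point $(p_0,\dots,p_n)\in Y$ with $\pi(p_0)=\dots=\pi(p_n)=0$. Then $(w,\dots,w)\in Y$ for every $w\in Z(K)$.
\end{lemma}

\begin{proof}
Let $I$ be the variety of pairs $(\pi,p)\in\Pi(K)\times Y$ such that $\pi(p_a)=0$ for every $a$. Its projection to $\Pi(K)$ is dense, so $\dim I\geq\dim\Pi$.

For a partition $\lambda$ of $\{0,\dots,n\}$ into $b$ blocks, let $Y_\lambda$ be the set of $p\in Y$ such that $p_a=p_{a'}$ exactly when $a$ and $a'$ lie in the same block. Polynomials of degree at most $S$ can take arbitrary values at $b\leq S$ distinct points, so the fibre of $I$ over each point of $Y_\lambda$ has dimension $\dim\Pi-bd$. It follows that $\dim Y_\lambda\geq bd$ for some $\lambda$. But the tuples that are constant on the blocks of $\lambda$ form a copy of $Z(K)^b$, which is irreducible of dimension $bd$. Therefore $Y$ contains all these tuples, and in particular the diagonal ones.
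\end{proof}

\begin{definition}
Let $\pi\in\mathcal P$ and let $B$ be a commutative ring. A \emph{$\pi$-cube of dimension $T$} over $B$ consists of vectors $y,h_1,\dots,h_T\in B^d$ and \emph{vertices} $w_\omega\in Z(B)$, one for each $\omega\subset[T]$, such that every coordinate of every $h_t$ is invertible and
\[
\pi_b(w_\omega)\Bigl(y+\sum_{t\in\omega}h_t\Bigr)_b=1\qquad\text{for all $\omega$ and all $1\leq b\leq d$.}
\]
We also allow $T=\infty$, in which case $\omega$ runs over the finite sets of positive integers.
\end{definition}

In other words, the vertices form a cube in the coordinates $1/\pi_1,\dots,1/\pi_d$. The reason for taking reciprocals is that when we follow the line given by Lemma \ref{line} to infinity, we arrive at a zero of $\pi$.

\begin{proof}[Proof of Proposition \ref{identity}]
If $Z$ is a point $w$, then $w$ is rational and the vectors $(L_i^w(x)^S)_i$ with $x\in\Q^r$ span $\Q^k$. Write the $j$th standard basis vector $e_j$ as a linear combination of them, absorb the coefficients into the vectors $v^\a_0$, and clear denominators. This gives the result with $R=1$. So let $d\geq1$.

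Let $B$ be the universal $\Q$-algebra equipped with an infinite-dimensional $\pi$-cube for every $\pi\in\mathcal P$. Its generators are the coordinates of all the $y$, $h_t$ and $w_\omega$, together with inverses for the coordinates of the $h_t$. Its relations are those in the definition. Such cubes exist over $\C$, so $B\neq0$. Let $\mathcal R$ be the $S$th tensor power of $B$ over $\Q$. Let $\mathcal M$ be the submodule of $\mathcal R^k$ generated by the vectors
\[
\bigl(a_{iu_0}(w)\otimes\dots\otimes a_{iu_n}(w)\bigr)_{i=1}^k,
\]
where $u_0,\dots,u_n\in[r]$ and $w$ is a vertex of one of the cubes.

We claim that $\mathcal M=\mathcal R^k$. If not, then the finitely generated module $\mathcal R^k/\mathcal M$ has a simple quotient, which is a residue field of $\mathcal R$. Let $K$ be the algebraic closure of that field. We obtain ring homomorphisms $\sigma_0,\dots,\sigma_n:B\to K$ and a non-zero vector $\gamma\in K^k$ such that the closed set
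\[
Y=\Bigl\{p\in Z(K)^S:\sum_i\gamma_i\prod_{a=0}^na_{iu_a}(p_a)=0\text{ for all }u_0,\dots,u_n\Bigr\}
\]
contains $\sigma w=(\sigma_0w,\dots,\sigma_nw)$ for every vertex $w$.

Fix $\pi\in\mathcal P$ and let $Y_\pi\subset K^{dS}$ be the image of $Y$ under $\pi\times\dots\times\pi$. It is closed, because $\pi$ is finite. Let $J$ be coordinatewise inversion on the torus $\mathbb T=(K^\times)^{dS}$, and let $Y'$ be the closure of $J(Y_\pi\cap\mathbb T)$ in $K^{dS}$. Note that $Y'\cap\mathbb T=J(Y_\pi\cap\mathbb T)$. By the definition of a $\pi$-cube, $Y'$ contains all the points $\sigma y+\sum_{t\in\omega}\sigma h_t$. Lemma \ref{line} shows that it contains a line $\sigma y+K\sigma h_t$, and every coordinate of $\sigma h_t$ is non-zero. Therefore, for all but finitely many $\tau\in K^\times$,
\[
\tau J(\tau\sigma y+\sigma h_t)=J(\sigma y+\tau^{-1}\sigma h_t)\in Y_\pi.
\]
The left-hand side is regular at $\tau=0$ and vanishes there, so $0\in Y_\pi$.

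Lemma \ref{diagonal} now implies that $Y$ contains the diagonal. Thus $\sum_i\gamma_iL_i^w(x)^S=0$ for all $w\in Z(K)$ and $x\in K^r$. Linear independence of elements of $\Q[Z][x]$ is unaffected by extending the field, so this contradicts our hypothesis and proves the claim.

In particular, $e_j\in\mathcal M$. Splitting the coefficients into pure tensors, we find vertices $w_1,\dots,w_M$, not necessarily distinct, and elements $v^\a_{a,i}=b_a^\a\,a_{i,u(\a,a)}(w_\a)$ with $b_a^\a\in B$, such that
\[
\sum_\a v^\a_{0,i}\otimes\dots\otimes v^\a_{n,i}=
\begin{cases}1\otimes\dots\otimes1&\text{if }i=j,\\0&\text{otherwise.}\end{cases}
\]
Let $\b_1=1,\b_2,\dots,\b_R$ be a basis of the $\Q$-linear span of 1 and the $v^\a_{a,i}$. After multiplying all the $b_a^\a$ by a positive integer $N_0$, we may write the $v^\a_{a,i}$ in the form \eqref{vectors} with integer coefficients. Comparing coefficients of $\b_{l_0}\otimes\dots\otimes\b_{l_n}$ gives \eqref{tensor} with $N=N_0^S$.

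The equations \eqref{vectors} involve finitely many generators of $B$. They follow from finitely many of its relations, by a calculation with finitely many denominators. Hence there are a finite set $\mathcal P_0\subset\mathcal P$ and an integer $T$ such that, in large characteristic, any choice of a $T$-dimensional $\pi$-cube over $\F$ for each $\pi\in\mathcal P_0$ specializes $(w_1,\dots,w_M)$ to an admissible tuple. We define our measure by choosing these cubes uniformly and independently.

It remains to count cubes. Let $\pi\in\mathcal P_0$. The coordinates on $Z$ are integral over $\Q[\pi_1,\dots,\pi_d]$, so in large characteristic the fibres of $\pi$ on $Z(\F)$ have bounded size. Thus there are $O(q^{d(T+1)})$ $\pi$-cubes of dimension $T$ in all. Also, only $O(q^{d-1})$ points $w$ have some $\pi_b(w)=0$. The remaining points of $W$ are mapped by $(1/\pi_1,\dots,1/\pi_d)$ to a set $W'\subset\F^d$ of density $\Omega(\eta)$. Since $\|1_{W'}\|_{U^T}\geq\E1_{W'}$, there are $\Omega(\eta^{2^T}q^{d(T+1)})$ choices of $y,h_1,\dots,h_T$ that give a cube in $W'$. Some $h_t$ has a zero coordinate in only $O(q^{d(T+1)-1})$ of them, and each of the others lifts to a $\pi$-cube with vertices in $W$. So if $C$ is large enough, a proportion $\Omega(\eta^{2^T})$ of the $\pi$-cubes have all their vertices in $W$. Multiplying over $\pi\in\mathcal P_0$ completes the proof.
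\end{proof}

\section{Some facts about the Fourier coefficients of derivatives}

We now collect three combinatorial lemmas. The first says that large frequencies of derivatives are additive up to a small set of errors.

\begin{lemma}\label{pieces}
Let $f$ be a bounded function on $G$ and let $0<\eta\leq1/2$. Let $H\subset G$ and $\phi:H\to G$ be such that $|\wh{\Delta_hf}(\phi(h))|\geq\eta$ for every $h\in H$. Then $H$ can be partitioned into a remainder of size at most $\eta|G|$ and at most $\eta^{-O(1)}$ pieces, with the following property. For each piece $H'$ and each positive integer $T$, the sum $\sum_{h\in H'}m_h\phi(h)$ takes at most $\eta^{-O(T)}$ values as $(m_h)$ runs over the integer vectors with
\begin{equation}\label{relation}
\sum_h|m_h|\leq T,\qquad\sum_hm_h=0,\qquad\sum_hm_hh=0.
\end{equation}
\end{lemma}

\begin{proof}
Let $H_0$ be any subset of $H$ of size at least $\eta|G|$, and put $b_t(h)=1_{H_0}(h)\chi(\phi(h)\cdot t)$. By \eqref{identities},
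\[
\eta^3\leq\E_t\E_{u,h}\Delta_tf(u)\ol{\Delta_tf(u+h)}b_t(h)\leq\E_t\|b_t\|_{U^2}.
\]
Hence $\E_t\|b_t\|_{U^2}^4\geq\eta^{12}$, which says that the graph of $\phi$ over $H_0$ contains at least $\eta^{12}|G|^3$ additive quadruples. By the Balog--Szemer\'edi--Gowers theorem \cite{Go,TV}, this graph has a subset $\Gamma$ with $|\Gamma|\geq\eta^{O(1)}|G|$ and $|\Gamma+\Gamma|\leq\eta^{-O(1)}|\Gamma|$. We remove the corresponding subset of $H$, and repeat until at most $\eta|G|$ points remain.

Let $\Gamma$ be the graph over one piece, and let $E$ be the set of values in question. Because $\Gamma$ is a graph, its translates by the elements of $\{0\}\times E$ are disjoint. They all lie in $(T+1)\Gamma-T\Gamma$, which has size at most $\eta^{-O(T)}|\Gamma|$ by the Pl\"unnecke--Ruzsa inequality \cite{TV}. The bound on $|E|$ follows.
\end{proof}

The second lemma identifies the errors that we can afford.

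\begin{lemma}\label{lowarity}
Let $n\geq1$ and let $g$ be a bounded function on $G$. For $a\in[n]$ and $h\in G^n$, let $E_a(h)\subset G$ be a non-empty set of size at most $1/\eta$ that does not depend on $h_a$. Suppose that for a proportion at least $\eta$ of $h\in G^n$ there is $\xi\in E_1(h)+\dots+E_n(h)$ with $|\wh{\Delta_hg}(\xi)|\geq\eta$. Then $\|g\|_{U^{n+1}}^2\geq\eta^{n+3}$.
\end{lemma}

\begin{proof}
Independently for each $a$, choose a random function $\theta_a$ that does not depend on $h_a$, with $\theta_a(h)$ uniform in $E_a(h)$. For some outcome,
\[
\E_h\bigl|\wh{\Delta_hg}(\theta_1(h)+\dots+\theta_n(h))\bigr|^2\geq\eta^{n+3}.
\]
By \eqref{identities}, the left-hand side equals $\E_{u,t}\E_h\Delta_h\Delta_tg(u)\prod_a\chi(\theta_a(h)\cdot t)$. Fix $u$ and $t$. Apart from $\mathcal C^n\Delta_tg(u+h_1+\dots+h_n)$, each factor is independent of some $h_a$. So $n$ applications of the Cauchy--Schwarz inequality bound the average over $h$ by $\|\Delta_tg\|_{U^n}$. By H\"older's inequality, $\E_t\|\Delta_tg\|_{U^n}\leq\|g\|_{U^{n+1}}^2$.
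\end{proof}

The third lemma will supply the points at which we evaluate the frequencies.

\begin{lemma}\label{blowup}
Let $X$ be a finite Abelian group, let $\B\subset X^n$ have density $\b$, and let $\lambda_{a,l}:G\to X$ be homomorphisms, for $a\in[n]$ and $l\in[R]$. Choose $x_a\in G$ and $y_{a,l}\in X$ uniformly and independently. Then with probability at least $\b^{(2R)^n}$ we have
\[
\bigl(y_{a,l_a}+\e_a\lambda_{a,l_a}(x_a)\bigr)_{a=1}^n\in\B\qquad\text{for all }l\in[R]^n\text{ and }\e\in\{0,1\}^n.
\]
\end{lemma}

\begin{proof}
Let $n=1$. The function $x\mapsto\E_y1_\B(y)1_\B(y+\lambda_{1,l}(x))$ has non-negative Fourier coefficients, and its coefficient at zero is at least $\b^2$. The product of these $R$ functions therefore has mean at least $\b^{2R}$.

For larger $n$, first choose the variables with $a<n$. Let $\B'$ be the set of $y\in X$ that extend all the resulting $(n-1)$-tuples to elements of $\B$. By induction and Jensen's inequality, $\B'$ has expected density at least $\b^{(2R)^{n-1}}$. Now apply the case $n=1$ to $\B'$, and use Jensen's inequality again.
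\end{proof}

\section{Computing with dual functions}\label{computing}

We come to the main step of the proof. Given $0<\d\leq1/2$, we say that a quantity is \emph{large} if it is at least $\d^C$, and that a set is \emph{small} if it has at most $\d^{-C}$ elements. Here $C$ depends only on the family, and may increase a bounded number of times during an argument. Unless $Z$ is a point, we assume that $q\geq\d^{-C_0}$, where $C_0$ is a sufficiently large constant.

\begin{proposition}\label{key}
Let $1\leq S\leq k-2$ and suppose that the family is $S$th-power independent. Let $g_1,\dots,g_k$ be bounded functions with $\Lambda^*(D_{S+1}g_1,\dots,D_{S+1}g_k)\geq\d$. Then $\|g_j\|_{U^S}$ is large for every $j$.
\end{proposition}

\begin{proof}
Fix $j$, let $n=S-1$, and take the integers given by Proposition \ref{identity}.

\smallskip\noindent\emph{Step 1: choosing frequencies.}
For each $i$ and each $h\in G^n$, choose $\phi_i(h)\in G$ independently at random, giving the value $\xi$ probability at least $|\wh{\Delta_hg_i}(\xi)|^2$. This is possible by Parseval's identity. Let $\d_1=\d^{2^n}$. By Corollary \ref{dualcor}(ii) and H\"older's inequality, we can fix the functions $\phi_i$ so that
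\[
\E_w\E_{z\in V_w^n}1_{V_w^\perp}\bigl(\phi_1(z^{(1)}),\dots,\phi_k(z^{(k)})\bigr)\prod_i\bigl|\wh{\Delta_{z^{(i)}}g_i}(\phi_i(z^{(i)}))\bigr|\geq\d_1.
\]
Let $A_i$ be the set of $h$ with $|\wh{\Delta_hg_i}(\phi_i(h))|\geq\d_1/2$. Call $(w,z)$ \emph{good} if $z^{(i)}\in A_i$ for every $i$ and $(\phi_i(z^{(i)}))_i\in V_w^\perp$. A random pair is good with probability at least $\d_1/2$.

If $n=0$ we can now finish. Each $\phi_i$ is a single element of $G$, the coefficient $|\wh{g_j}(\phi_j)|$ is large, and $(\phi_i)_i\in V_w^\perp$ for a large proportion of $w$. Proposition \ref{identity} gives an admissible tuple of such $w$, and by \eqref{tensor} we have $\sum_\a v_0^\a=Ne_j$. Hence $\phi_j=0$, and $\|g_j\|_{U^1}$ is large. From now on let $n\geq1$.

\smallskip\noindent\emph{Step 2: making the frequencies nearly additive on lines.}
A \emph{line in direction $a$} is a subset of $G^n$ obtained by fixing every coordinate except the $a$th. We identify it with $G$ by means of that coordinate. For each $i$ and each line $\ell$, apply Lemma \ref{pieces} to $\phi_i$ on $A_i\cap\ell$. Here we take $\eta=\d_1/4kn$, and $f$ is the derivative of $g_i$ with respect to the $n-1$ fixed coordinates. Each $z^{(i)}$ is uniformly distributed, so the probability that some $z^{(i)}$ lies in one of the remainders for $A_i$ is at most $\d_1/4$.

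Now select one piece at random for each $i$ and $\ell$ (where there is one), independently. Retain a point of $A_i$ if it lies in the selected piece of each of the $n$ lines through it. A good pair that avoids the remainders stays good with large probability. We fix a selection for which a large proportion $\d_2$ of pairs are good, and from now on $A_i$ denotes the retained set.

Let $T=2+2\max_{\a,a,i}\sum_l|c^\a_{a,i,l}|$. For every $i$ and $\ell$ we now have a small set $E_i(\ell)$ that contains 0 and satisfies
\begin{equation}\label{errors}
\sum_{h\in A_i\cap\ell}m_h\phi_i(h)\in E_i(\ell)\qquad\text{whenever \eqref{relation} holds.}
\end{equation}

\smallskip\noindent\emph{Step 3: linking the different systems.}
Different values of $w$ might use unrelated parts of $A_i$. To deal with this, we connect them all to common base points. For $b,h\in G^n$, let $\square(b,h)=\prod_a\{b_a,h_a\}$. Let $\theta=(\d_2/2k)^{2^n}$, and let $A_i'$ be the set of $h\in A_i$ such that $\square(b,h)\subset A_i$ for a proportion less than $\theta$ of $b$. A random box lies in $A_i'$ with probability at most $\theta$. So Lemma \ref{blowup}, with $X=G$, $R=1$ and each $\lambda_{a,1}$ the identity, shows that $A_i'$ has density at most $\d_2/2k$.

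For $b\in(G^k)^n$, define $b^{(i)}\in G^n$ in the same way as $z^{(i)}$. Let $\B_w$ be the set of $(b,z)\in(G^k)^n\times V_w^n$ such that $(w,z)$ is good and $\square(b^{(i)},z^{(i)})\subset A_i$ for every $i$. By the previous paragraph, the average density of $\B_w$ is at least $\d_3=\theta^k\d_2/2$. Let $W_b$ be the set of $w$ such that $(b,z)\in\B_w$ for a proportion at least $\d_3/3$ of $z$. Then $W_b$ has density at least $\d_3/3$ for a proportion at least $\d_3/3$ of $b$.

Apply Proposition \ref{identity} to each of these sets $W_b$. The measure there does not depend on $b$, so by averaging we find a single admissible tuple $(w_1,\dots,w_M)$ that lies in $W_b^M$ for a large proportion of $b$. We fix this tuple, together with the associated $\b_l$ and $v_a^\a$.

Let $X=G^k\times V_{w_1}\times\dots\times V_{w_M}$, and write its elements as $y=(y^0,y^1,\dots,y^M)$. Let $\B$ be the set of $(y_1,\dots,y_n)\in X^n$ such that
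\[
\bigl((y_1^0,\dots,y_n^0),(y_1^\a,\dots,y_n^\a)\bigr)\in\B_{w_\a}\qquad\text{for every }\a\in[M].
\]
Once $b=(y_1^0,\dots,y_n^0)$ is fixed these $M$ conditions are independent, so $\B$ has large density.

\smallskip\noindent\emph{Step 4: prescribing differences.}
Define $\lambda_{a,l}:G\to X$ by
\[
\lambda_{a,l}(x)=\bigl((\b_lx,\dots,\b_lx),\,v_a^1x,\dots,v_a^Mx\bigr).
\]
By Lemma \ref{blowup}, we can fix points $y_{a,l}\in X$ and a set $\Omega\subset G^n$ of large density such that, for $x\in\Omega$, all the tuples $(y_{a,l_a}+\e_a\lambda_{a,l_a}(x_a))_a$ lie in $\B$.

Fix $i$ for the moment. In each direction $a$ we consider the ordered pairs of elements of $G$
\[
\langle l\rangle=\bigl((y_{a,l}^0)_i,\ (y_{a,l}^0)_i+\b_lx_a\bigr),\qquad
[\a]=\bigl((y_{a,1}^\a)_i,\ (y_{a,1}^\a)_i+v^\a_{a,i}x_a\bigr),
\]
where $1\leq l\leq R$ and $1\leq\a\leq M$. They depend on $x$ only through $x_a$. Given one such pair $P_a=(P_{a,0},P_{a,1})$ in each direction, let
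\[
\Phi_i(P_1,\dots,P_n)=\sum_{\e\in\{0,1\}^n}(-1)^{n-|\e|}\phi_i(P_{1,\e_1},\dots,P_{n,\e_n}).
\]
For $x\in\Omega$, the definition of $\B$ tells us two things. First, if each $P_a$ is either of the form $\langle l_a\rangle$ or equal to $[\a]$, with a single $\a$ throughout, then every point in this sum belongs to $A_i$. Secondly, since $v_0^\a\in U_{w_\a}$,
\begin{equation}\label{systemrelation}
\sum_{i=1}^kv^\a_{0,i}\,\Phi_i([\a],\dots,[\a])=0\qquad\text{for every }\a.
\end{equation}

\smallskip\noindent\emph{Step 5: the calculation.}
For two functions $\Psi,\Psi':\Omega\to G$, write $\Psi\equiv\Psi'$ if $\Psi(x)-\Psi'(x)\in E_1(x)+\dots+E_n(x)$ for every $x\in\Omega$, where each $E_a(x)$ is a small non-empty set that does not depend on $x_a$. We may multiply such congruences by fixed elements of $\F$, and we may add or chain together boundedly many of them.

Suppose that in each direction other than $a$ we have chosen either $[\a]$ or one of the pairs $\langle l\rangle$. We claim that
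\[
\Phi_i(\dots,[\a],\dots)\equiv\sum_{l=1}^Rc^\a_{a,i,l}\,\Phi_i(\dots,\langle l\rangle,\dots),
\]
where the displayed entry is the $a$th. Indeed, fix all the coordinates of $\e$ other than $\e_a$. The corresponding terms on the two sides involve points of $A_i$ on a single line $\ell$ in direction $a$, and this line does not depend on $x_a$. By \eqref{vectors}, the difference between the two sides is a combination of values of $\phi_i$ whose coefficients satisfy \eqref{relation}. So it lies in $E_i(\ell)$, by \eqref{errors}. Summing over the $2^{n-1}$ lines proves the claim.

Applying the claim in each direction in turn, we obtain
\[
\Phi_i([\a],\dots,[\a])\equiv\sum_{l_1,\dots,l_n}\Bigl(\prod_{a=1}^nc^\a_{a,i,l_a}\Bigr)\Phi_i(\langle l_1\rangle,\dots,\langle l_n\rangle).
\]
Substitute this into \eqref{systemrelation}, expand $v^\a_{0,i}$ by \eqref{vectors}, and sum over $\a$. By \eqref{tensor}, the result is
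\[
0\equiv\sum_{i=1}^k\sum_{l_0,\dots,l_n}\Bigl(\sum_\a\prod_{a=0}^nc^\a_{a,i,l_a}\Bigr)\b_{l_0}\Phi_i(\langle l_1\rangle,\dots,\langle l_n\rangle)=N\,\Phi_j(\langle1\rangle,\dots,\langle1\rangle).
\]
The characteristic is large, so we may divide by $N$. Let $h_a=(y^0_{a,1})_j+x_a$. Every term of $\Phi_j(\langle1\rangle,\dots,\langle1\rangle)$ other than $\phi_j(h)$ is independent of some $x_a$, and therefore $\phi_j(h)\equiv0$. Also, $h\in A_j$ whenever $x\in\Omega$, so $|\wh{\Delta_hg_j}(\phi_j(h))|$ is large for such $x$. Since $h$ is a translate of $x$, Lemma \ref{lowarity} applies and shows that $\|g_j\|_{U^{n+1}}$ is large.
\end{proof}

\section{Proof of the main result}\label{final}

It remains to pass from dual functions to arbitrary ones, and to deduce the statements in the introduction.

\begin{proof}[Proof of Theorem \ref{main}]
We keep the conventions of \S\ref{computing}. Let $\mathcal H(e)$ be the assertion that, for every $\d$ and all bounded functions with $\Lambda^*(f_1,\dots,f_k)\geq\d$, each $\|f_j\|_{U^e}$ is large. Lemma \ref{gvn} gives $\mathcal H(k-1)$. We shall show that $\mathcal H(S+1)$ implies $\mathcal H(S)$ whenever $s+1\leq S\leq k-2$.

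Suppose that $\Lambda^*(f_1,\dots,f_k)$ is large, and fix $i$. Choose numbers $\zeta_w$ of modulus 1 with $\zeta_w\Lambda_w(f_1,\dots,f_k)\geq0$. For each $w$ the point $L_i^w(x)$ is uniformly distributed, so there is a bounded function $g_i$ such that
\begin{equation}\label{stash}
\E_w\zeta_w\Lambda_w(f_1,\dots,f_{i-1},f,f_{i+1},\dots,f_k)=\E_uf(u)g_i(u)\qquad\text{for every }f.
\end{equation}
Taking $f=f_i$, we see that $\|g_i\|_2$ is large. Taking $f=\ol{g_i}$ and applying $\mathcal H(S+1)$, we see that $\|g_i\|_{U^{S+1}}$ is large. Taking $f=D_{S+1}g_i$, we see that $\Lambda^*$ remains large when $f_i$ is replaced by $D_{S+1}g_i$.

Make this replacement, and then use the same argument to replace each of the other functions in turn by a dual function of order $S+1$. Proposition \ref{key} now tells us that $\|g_i\|_{U^S}$ is large. Return to the original functions and take $f=D_Sg_i$ in \eqref{stash}. We conclude that any one function can be replaced by a dual function of order $S$, without changing the others, in such a way that $\Lambda^*$ remains large.

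Given $j$, do this successively for every $i\neq j$. Corollary \ref{dualcor}(i) then shows that $\|f_j\|_{U^S}$ is large, which proves $\mathcal H(S)$.

After at most $k$ steps we reach $\mathcal H(s+1)$. Apply it with $\d=\Lambda^*(f_1,\dots,f_k)/2$, which we may assume is positive. It shows that either $\min_i\|f_i\|_{U^{s+1}}\geq\d^C$, or else $Z$ is not a point and $q^{-1}\geq\d^{C_0}$. This gives the upper bound.

Finally, suppose that the $S$th powers are dependent for some $S\geq1$. The family is defined over $\Q$, so there is a relation $\sum_i\gamma_iL_i^w(x)^S=0$ with integer coefficients and some $\gamma_j\neq0$. It remains valid in large characteristic. Let $\ell$ be a non-zero linear functional on $G$, and put $f_i(u)=\chi(\gamma_i\ell(u)^S)$. Then every $\Lambda_w$ equals 1, while
\[
\|f_j\|_{U^S}^{2^S}=\E_{h\in\F^S}\chi(\pm S!\,\gamma_jh_1\cdots h_S)\leq (S-1)/q.
\]
Taking $S=s$ completes the proof.
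\end{proof}

\begin{proof}[Proof of Theorem \ref{varieties}]
Take $Z=V$, $G=\F$ and $L_i^w(x,t)=x+tw_i$. The family is non-degenerate, because $V$ is irreducible and lies in no hyperplane $u_i=u_j$. For each $x$ and each $t\neq0$, the map $w\mapsto(x+tw_i)_i$ permutes $V(\F)$. Hence $\Lambda_V=\E_w\Lambda_w+O(1/q)$ for bounded functions.

By invariance, the family is $S$th-power independent if and only if the functions $u_i^S$ are independent on $V$. Differentiating with respect to $x$ turns a relation of degree $S+1$ into one of degree $S$. So independence in degree $s+1$ implies independence in all higher degrees. The upper bound now follows from Theorem \ref{main} and the monotonicity of the uniformity norms. For the converse, use the phases constructed at the end of the previous proof, with $S=s+1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{forms}]
Let $D$ be the common degree, and take $Z=\A^m$ and $L_i^w(x,t)=x+tP_i(w)$. Over $\C$, these forms take the same tuples of values as the polynomials $x+P_i(y)$, so their powers satisfy the same relations. As before, independence in one degree implies independence in all higher degrees.

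Substitute $y=\tau w$ and average over $\tau\in\F^\times$. The average in the corollary becomes
\[
\frac q{q-1}\sum_\psi\E_w\E_{x,t}\,\psi(t)\prod_if_i(x+tP_i(w)),
\]
where $\psi$ runs over the multiplicative characters of order dividing $D$, with $\psi(0)=0$. The trivial character contributes $\E_w\Lambda_w+O(1/q)$, to which Theorem \ref{main} applies. For all but a proportion $O(1/q)$ of $w$, the $k+1$ forms $t$ and $x+tP_i(w)$ are pairwise independent. By Lemma \ref{gvn}, each other character therefore contributes $O(\|\psi\|_{U^k}+1/q)$. Weil's bound for character sums, applied whenever the $2^k$ shifts $\omega\cdot h$ are distinct, gives $\|\psi\|_{U^k}^{2^k}=O(q^{-1/2})$. This proves the upper bound, and the converse is proved as before.
\end{proof}

\begin{proof}[Proof of Corollary \ref{squares}]
The coordinate forms on $W$ are distinct and all take the value 1 at $(1,\dots,1)\in W$, so they are pairwise independent. Their $S$th powers are independent for every $S\geq2$, since this is already true on $V$. By Theorems \ref{varieties} and \ref{main}, if the form $\Theta=(\Lambda_V-\Lambda_W)/2$ has large modulus at some bounded functions, then they all have large $U^2$ norm.

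Suppose that $|\Theta(f_1,\dots,f_k)|\geq\d$ and $q\geq\d^{-C_0}$. Each coordinate is uniformly distributed on $V(\F)$ and on $W(\F)$, so the argument that follows \eqref{stash} applies to $\Theta$. It replaces every $f_i$ by a dual function of order 2 while keeping $|\Theta|$ large. By \eqref{identities}, the Fourier coefficients of such a function have absolute sum at most 1. Hence there is $\xi\in\F^k$ for which
\[
\bigl|\E_{u\in V(\F)}\chi(\xi\cdot u)-\E_{u\in W(\F)}\chi(\xi\cdot u)\bigr|
\]
is large.

If $\xi$ annihilates $W(\F)$, then this difference is zero. Otherwise, the second average vanishes. In large characteristic the reduction of $V$ spans the reduction of $W$, so $\xi\cdot u=0$ for only a proportion $O(1/q)$ of $u\in V(\F)$. Averaging over dilations then shows that the first average is $O(1/q)$. For sufficiently large $C_0$ this is a contradiction, and therefore $\Theta(f_1,\dots,f_k)=O(q^{-1/C_0})$.
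\end{proof}

\end{document}
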